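\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{The arithmeticity of higher rank symmetry in simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Der{Der}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\con{con}
\DeclareMathOperator\lev{lev}
\DeclareMathOperator\nub{nub}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Sp{Sp}

\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\newcommand\R{\mathbf{R}}
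\newcommand\F{\mathbf{F}}
\newcommand\fg{\mathfrak{g}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fr{\mathfrak{r}}
\newcommand\cW{\mathcal{W}}

\begin{document}
\maketitle

\section{Introduction}\label{sec:intro}

Let $k$ be a finite extension of $\Q_p$, and let $\mathbf H$ be a connected, simply connected, absolutely almost simple $k$-group with $\rank_k\mathbf H\geq 2$. We call $H=\mathbf H(k)$ a {\em higher rank $p$-adic group}. The basic example is $\SL_3(\Q_p)$.

A torsion-free lattice $\Delta$ in $H$ is arithmetic, by a theorem of Margulis \cite{Ma}. The quotient $B_\Delta$ of the Bruhat--Tits building by $\Delta$ is a finite complex whose universal cover carries an action of the whole group $H$. Can a finite complex have this kind of symmetry for a reason that has nothing to do with arithmetic?

In Riemannian geometry there is a general answer. Farb and Weinberger \cite{FW2} showed that a closed aspherical manifold whose universal cover has a nondiscrete isometry group is an orbibundle with locally homogeneous fibers. Farb and Mohammadi \cite{FM} proved a simplicial version for complexes that are already known to be homeomorphic to some $B_\Delta$. They noted that the many counterexamples seem to rule out a theorem about general complexes. Nondiscreteness alone does say very little, as trees and right-angled buildings show.

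We prove that there is a general theorem once the symmetry has higher rank. It makes no assumption on the topology of the complex, on its curvature, or on its fundamental group. The action is not assumed to be cocompact, or to be related in any way to the deck group.

\begin{theorem}\label{thm:complex}
Let $C$ be any finite simplicial complex, with universal cover $Y$ and fundamental group $\Gamma$. Suppose that a higher rank $p$-adic group $H$ acts nontrivially on $Y$. Then there are a subgroup $\Gamma_0\leq\Gamma$, a connected $H$-invariant subcomplex $Y_0\subseteq Y$, and a semisimple $p$-adic algebraic group $Q$ such that:
\begin{enumerate}
\item Every simple ideal of $\Lie(Q)$ contains a copy of $\Lie(H)$.
\item Modulo a finite normal subgroup, $\Gamma_0$ is a cocompact arithmetic lattice $\Delta$ in $Q$.
\item $\Gamma_0$ acts cocompactly on $Y_0$, and there is a quasi-isometry from $Y_0$ to the Bruhat--Tits building of $Q$ which is coarsely equivariant for both $\Gamma_0$ and $H$.
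\end{enumerate}
In particular, if $C$ is aspherical then there is a $\pi_1$-injective map $B_\Delta\to C$.
\end{theorem}

Here $Q$ may be disconnected as an algebraic group. We call a reducible lattice arithmetic if it is virtually a product of irreducible arithmetic lattices.

The Riemannian theory starts from the fact that isometry groups are Lie groups. The group $\Aut(Y)$ is only totally disconnected and locally compact ({\em tdlc}), and the Gleason--Yamabe theorem says nothing about such groups. Our main result is a $p$-adic substitute for that theorem, in which higher rank plays the part of connectedness.

\begin{theorem}\label{thm:lie}
Let $H$ be a higher rank $p$-adic group, let $G$ be any tdlc group, and let $\varphi:H\to G$ be a nontrivial continuous homomorphism.
\begin{enumerate}
\item There are an open subgroup $O\leq G$ containing $\varphi(H)$ and a compact normal subgroup $Z$ of $O$ such that $O/Z$ is a $p$-adic Lie group.
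\item If $G$ contains a lattice, then $O$ and $Z$ can be chosen so that $O/Z$ is an open subgroup of finite index in $\Aut(\fs)$. Here $\fs$ is a semisimple Lie algebra over $\Q_p$, and every simple ideal of $\fs$ contains a copy of $\Lie(H)$.
\end{enumerate}
\end{theorem}

The point is that $O$ is open. The presence of $H$ forces an analytic structure on a whole neighborhood of the identity in $G$, modulo $Z$. The same is true of certain countable groups, for which there is no continuity to assume.

\begin{theorem}\label{thm:arith}
Let $\Lambda=\mathbf G(\Z[1/p])$, where $\mathbf G$ is a simply connected, almost simple Chevalley group of rank at least $2$; for example $\Lambda=\SL_3(\Z[1/p])$. The image of any homomorphism from $\Lambda$ to any tdlc group lies in an open subgroup which is a $p$-adic Lie group modulo a compact normal subgroup.
\end{theorem}

Margulis superrigidity describes the linear representations of $\Lambda$. Theorem \ref{thm:arith} produces a linear representation, the adjoint one, from a target with no linear structure. It has the following consequences.

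\begin{corollary}\label{cor:abstract}
Let $\Lambda$ be as in Theorem \ref{thm:arith}.
\begin{enumerate}
\item Let $\Lambda\to\Pi$ be a homomorphism to any group, and let $\Sigma\leq\Pi$ be commensurated by its image. Then either $\Lambda$ normalizes a subgroup commensurable with $\Sigma$, or a finite index subgroup of $\Sigma$ has a linear representation over $\Z_p$ with infinite image.
\item If $\Lambda$ acts with an unbounded orbit on the universal cover of a finite complex $C$, then $\pi_1(C)$ has a subgroup which, modulo a finite normal subgroup, is an arithmetic lattice in a real or $p$-adic semisimple group of rank at least $2$.
\end{enumerate}
\end{corollary}

\noindent{\bf Remarks.}
\begin{enumerate}
\item Theorem \ref{thm:lie} fails in rank one, and its direct analogue fails in positive characteristic. The group $Z$ cannot be omitted, and $\Gamma_0$ can have infinite index in $\Gamma$. See \S\ref{sec:examples}. We do not know whether Theorem \ref{thm:complex} holds in positive characteristic, or whether Theorem \ref{thm:arith} holds for lattices in $H$ itself.

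\item Shalom and Willis \cite{SW} proved that $\mathbf G(\Z)$ always satisfies the first alternative of Corollary \ref{cor:abstract}(1). This is false for $\Lambda$, which commensurates $\mathbf G(\Z)$. The corollary shows that it can fail only in the presence of $p$-adic linear quotients. For a homomorphism from $\Lambda$ to a tdlc group, \cite{SW} describes the closure of the image, whereas Theorem \ref{thm:arith} describes an open subgroup around it. We use their results to pass from $H$ to $\Lambda$. See \cite{SVW} for recent work in their direction.

\item Caprace and Monod \cite{CM} prove arithmeticity theorems for lattices in products, starting from a linear representation. The classification of lattice envelopes by Bader, Furman and Sauer \cite{BFS} leaves tdlc envelopes as a separate alternative, and that alternative is our subject. For real groups acting on manifolds, conclusions like that of Theorem \ref{thm:complex} were obtained by Lubotzky and Zimmer \cite{LZ}, under ergodicity hypotheses and again starting from a linear representation.

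\item The proofs rest on the theory of tidy subgroups and contraction groups of Willis, Baumgartner and Gl\"ockner \cite{BW,GW,Wi2,Wi3}. Caprace and De Medts \cite{CD} used contraction groups to recognize $p$-adic groups among boundary-transitive groups of tree automorphisms. Reid \cite{Re} studied nubs of commuting automorphisms and the subgroups generated by opposite contraction groups. The argument of \S\ref{sub:kernel} is modeled on the proofs that commutator relations define a central extension \cite{St,VW}.
\end{enumerate}

The idea of the proof is that a subgroup $A\cong\Z^2$ of a split torus of $H$ cuts a compact open subgroup of $G$ into finitely many pieces, each normalized by a nontrivial element of $A$. The root groups of $H$ that this element does not centralize still generate $H$. We use this to remove, one after another, three obstructions to linearity: contraction groups that are not closed, contraction groups that are not $p$-adic, and a noncentral kernel of the adjoint representation.

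\bigskip
\noindent
{\bf Outline of paper. }Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:proof} contains the proofs. Section \ref{sec:examples} gives examples that mark the limits of the theorems.

\bigskip
\noindent
{\bf Standing assumption. }Simplicial complexes are connected and locally finite. Actions on them are simplicial, and actions of topological groups have open vertex stabilizers. Lie algebras are taken over $\Q_p$.

\section{Automorphisms of totally disconnected groups}\label{sec:prelim}

In this section $G$ is a second countable tdlc group. Elements of $G$ are regarded as automorphisms by conjugation.

\subsection{Contraction groups and the nub}

For an automorphism $a$ of $G$ put
\begin{align*}
\con(a)&=\{x\in G: a^n(x)\to 1\mbox{ as }n\to+\infty\},\\
\lev(a)&=\{x\in G: \{a^n(x):n\in\Z\}\mbox{ is relatively compact}\}.
\end{align*}
These are subgroups, and $\lev(a)$ normalizes $\con(a)$ and $\con(a^{-1})$. A compact open subgroup $V$ is {\em tidy} for $a$ if it minimizes $[a(V):a(V)\cap V]$. When $G$ is compact, the tidy subgroups are the open $a$-stable subgroups. The intersection of all tidy subgroups is denoted by $\nub(a)$.

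\begin{fact}[{\cite[\S3]{BW}, \cite[\S\S2--4]{Wi3}}]\label{fact:nub}
\hfill
\begin{enumerate}
\item If $V$ is tidy for $a$, then $V\cap\lev(a)=\bigcap_{n\in\Z}a^n(V)$ and
$$V=(V\cap\con(a))\,(V\cap\lev(a))\,(V\cap\con(a^{-1})).$$
Every compact open subgroup containing $\nub(a)$ contains a tidy subgroup.
\item $\nub(a)$ is the largest compact $a$-stable subgroup on which $a$ acts ergodically. It has no proper open $a$-stable subgroup. It is the closure of $\con(a)\cap\lev(a)$. In particular it is normalized by $\lev(a)$, and $\nub(a^n)=\nub(a)$ for $n\neq0$.
\item The closure of $\con(a)$ is $\con(a)\nub(a)$, and $\con(a)$ is closed if and only if $\nub(a)=1$.
\item If $N$ is a closed normal $a$-stable subgroup, then the contraction group of $a$ on $G/N$ is the image of $\con(a)$.
\end{enumerate}
\end{fact}

For a finitely generated abelian group $A$ of automorphisms, Willis \cite{Wi2} found a compact open subgroup $V=V_0V_1\cdots V_q$ with the following properties (see also \cite[\S2]{SW}). Each $V_j$ is a closed subgroup. For $a\in A$, one of $V_j$ and $a(V_j)$ contains the other, and the logarithm of their relative index defines a homomorphism from $A$ to a cyclic subgroup of $\R$. A homomorphism $\Z^2\to\Z$ has nontrivial kernel, so we obtain the following.

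\begin{fact}\label{fact:flat}
Let $A\cong\Z^2$ act on $G$ by automorphisms. Then some compact open subgroup of $G$ is a product of finitely many closed subgroups, each stable under some nontrivial element of $A$.
\end{fact}

\subsection{Closed contraction groups}

By a {\em unipotent $p$-adic group} we mean the group of $\Q_p$-points of a unipotent algebraic group. The exponential map of such a group is a homeomorphism, so its continuous automorphisms are determined by their derivatives.

\begin{fact}[{\cite[Theorem B and Proposition 1.1]{GW}}]\label{fact:gw}
Suppose that $N=\con(a)$ is closed. Then $a^n\to1$ uniformly on compact subsets of $N$. The torsion elements and the infinitely divisible elements form closed subgroups, and $N$ is their direct product. The divisible factor is a direct product of unipotent $\ell$-adic groups, for finitely many primes $\ell$.
\end{fact}

We write $N=N_p\times N'$, where $N_p$ is the $p$-adic factor and $N'$ is the product of all the others. Every continuous homomorphism $\Q_p\to N$ has image in $N_p$. An element $x\in N$ lies in $N'$ exactly when the procyclic group $\overline{\langle x\rangle}$ has a finite Sylow $p$-subgroup. Note that this condition does not mention $a$.

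Every $x\in N$ is a commutator with $a$. Indeed, the product $y=x\,a(x)\,a^2(x)\cdots$ converges in $N$, and
\begin{equation}\label{eq:comm}
x=y\,a(y)^{-1}.
\end{equation}

\subsection{Root subgroups of $H$}\label{sub:roots}

Let $H$ be a higher rank $p$-adic group. Every proper normal subgroup of $H$ is finite and central \cite[\S7.2]{PlR}, and every proper open subgroup is compact \cite{Pr}. In particular $H$ has no nontrivial continuous homomorphism to a profinite group. By \cite[I.1.6.2]{Ma} there is an algebraic homomorphism with finite kernel $H_0\to H$, where $H_0$ is $\SL_3(\Q_p)$ or $\Sp_4(\Q_p)$.

Fix a maximal split torus of $H_0$, and let $A\cong\Z^2$ be the group of elements $\lambda(p)$, where $\lambda$ is a cocharacter of this torus. For a root $\alpha$ and $a=\lambda(p)$ we write $\alpha(a)=\langle\alpha,\lambda\rangle\in\Z$. The root group $U_\alpha\cong\Q_p$ is contracted by $a$ if $\alpha(a)>0$. The group $H_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$ contains $\alpha^\vee(p)$, and it commutes with $a$ if $\alpha(a)=0$.

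Call two roots {\em linked} if they are neither proportional nor orthogonal. In types $A_2$ and $C_2$, any two roots are joined by a chain of linked roots.

\begin{fact}\label{fact:generate}
If $1\neq a\in A$, then the groups $U_\alpha$ with $\alpha(a)\neq0$ generate $H_0$.
\end{fact}

To see this, note that at most one pair $\pm\beta$ is omitted. If $\alpha$ is linked to $\beta$, then the reflection in $\alpha$ is realized in $H_\alpha$ and conjugates $U_{\pm\beta}$ to root groups that are not omitted.

We will also use Mautner's lemma \cite[II.3.2]{Ma}. In a continuous unitary representation of a topological group, a vector fixed by an element $a$ is fixed by every element that $a$ or $a^{-1}$ contracts.

\section{Proving arithmeticity}\label{sec:proof}

Let $\varphi:H\to G$ be as in Theorem \ref{thm:lie}. We are free to replace $G$ by an open subgroup containing $\varphi(H)$, or by its quotient by a compact normal subgroup. Both operations keep $\varphi$ nontrivial, and both preserve the existence of a lattice. An open subgroup that contains the image of $H_0$ contains $\varphi(H)$, because its preimage in $H$ is open and noncompact.

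Choose a compact open subgroup $U$, replace $G$ by $\langle U,\varphi(H)\rangle$, and divide by the normal core of $U$. Now $G$ acts faithfully on the countable set $G/U$, so it is second countable. From here on we omit $\varphi$ from the notation. For $a\in A$, the groups $\con(a)$, $\lev(a)$ and $\nub(a)$ are always taken in the ambient group.

\subsection{Removing the nub}

\begin{proposition}\label{prop:nub}
All nontrivial elements of $A$ have the same nub $Z_0$. The normalizer of $Z_0$ is open and contains $H_0$.
\end{proposition}

\begin{proof}
For each root $\alpha$ choose $1\neq a_\alpha\in A$ with $\alpha(a_\alpha)=0$, and put $Z_\alpha=\nub(a_\alpha)$. Let $\alpha$ and $\beta$ be linked. The group $H_\beta A$ commutes with $a_\beta$. It therefore normalizes $Z_\beta$ and acts unitarily on $L^2(Z_\beta)$.

Let $f\in L^2(Z_\beta)$ be fixed by $a_\alpha$. Since $\beta(a_\alpha)\neq0$, Mautner's lemma shows that $f$ is fixed by $H_\beta$, hence by $\beta^\vee(p)$. Since $\alpha(\beta^\vee(p))\neq0$, the elements $a_\alpha$ and $\beta^\vee(p)$ generate a subgroup of finite index in $A$. So $f$ is fixed by a nontrivial power of $a_\beta$, and it is constant by Fact \ref{fact:nub}(2).

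Thus $a_\alpha$ is ergodic on $Z_\beta$, and $Z_\beta\subseteq Z_\alpha$. By symmetry the two groups are equal. Following chains of linked roots, we see that all the $Z_\alpha$ are one group $Z_0$. It is normalized by each $H_\alpha$, hence by $H_0$.

Now let $1\neq a\in A$ be arbitrary, and put $K=\nub(a)$. By Mautner's lemma and Fact \ref{fact:generate}, a function in $L^2(Z_0)$ fixed by $a$ is fixed by $H_0$, so it is constant. Hence $Z_0\subseteq K$.

For the reverse inclusion, keep $\alpha$ and $\beta$ as above. The compact group $K$ is $A$-stable, and $Z_0$ is the nub on $K$ of both $a_\alpha$ and $a_\beta$. So $Z_0$ is the intersection of the open $a_\alpha$-stable subgroups of $K$, and also of the open $a_\beta$-stable ones. Let $K_1\leq K$ be open and $a_\alpha$-stable. It contains $Z_0$, so by compactness it contains an open $a_\beta$-stable subgroup. Therefore $\bigcap_na_\beta^nK_1a_\beta^{-n}$ is open in $K$. This subgroup is stable under $a_\alpha$ and $a_\beta$, hence under a nontrivial power of $a$. By Fact \ref{fact:nub}(2) it equals $K$. So $K_1=K$ for every choice of $K_1$, and $Z_0=K$.

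Finally, each factor in Fact \ref{fact:flat} lies in $\lev(a)$ for some $1\neq a\in A$, and so normalizes $\nub(a)=Z_0$. The product of these factors is open.
\end{proof}

Replace $G$ by $N_G(Z_0)/Z_0$. By parts (3) and (4) of Fact \ref{fact:nub}, the group $\con(a)$ is now closed for every $1\neq a\in A$.

\subsection{The Lie structure}

\begin{proposition}\label{prop:unipotent}
For every $1\neq a\in A$, the group $\con(a)$ is a unipotent $p$-adic group.
\end{proposition}

\begin{proof}
Suppose that $\con(a)'\neq1$. This group is closed and $A$-stable. It is not discrete, since $a$ contracts it. By Fact \ref{fact:flat} it contains a nontrivial compact subgroup $K$ normalized by some $1\neq b\in A$.

For each $n\in\Z$, the conjugate of $K$ by $(ab^n)^m$ is $a^mKa^{-m}$, which tends to $1$ as $m\to\infty$. So $ab^n\neq1$ and $K\subseteq\con(ab^n)$. By the criterion following Fact \ref{fact:gw}, we have $K\subseteq\con(ab^n)'$.

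If $\alpha(b)\neq0$, choose $n$ with $\alpha(ab^n)>0$. Then $U_\alpha$ maps into the complementary direct factor $\con(ab^n)_p$, so it commutes with $K$. By Fact \ref{fact:generate}, all of $H_0$ commutes with $K$. This is absurd, because $a\in H_0$ contracts $K$.
\end{proof}

Fix $1\neq a\in A$ and a subgroup $V$ tidy for $a$. Put
$$S=\langle\con(a),\con(a^{-1})\rangle,\qquad V_0=V\cap\lev(a).$$
Then $SV_0$ is a subgroup in which $S$ is normal. It contains $V$, so it is open. By Fact \ref{fact:generate}, $S$ contains $H_0$. Hence $SV_0$ contains $H$, and so does its normal subgroup $S$.

\begin{lemma}\label{lem:perfect}
The group $S$ does not depend on $a$, and it is perfect.
\end{lemma}

\begin{proof}
Let $1\neq b\in A$. The open subgroup $SV_0$ contains $b$, so it contains $\con(b)$. Since $b\in S$, equation \eqref{eq:comm} gives $\con(b)\subseteq S$. By symmetry $S$ is independent of $a$. The same equation now shows that the generators of $S$ are commutators in $S$.
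\end{proof}

Let $Z_1$ be the centralizer of $S$ in $V_0$. It is compact and normal in $SV_0$. Put $L=SV_0/Z_1$. The next proposition completes the proof of Theorem \ref{thm:lie}(1).

\begin{proposition}\label{prop:lie}
$L$ is a $p$-adic Lie group.
\end{proposition}

\begin{proof}
For $1\neq b\in A$ we have $\con(b)\cap Z_1\subseteq\nub(b)=1$. So the contraction groups in $L$ are closed, isomorphic copies of those in $G$. In particular $L$ has arbitrarily small subgroups tidy for $a$.

The compact group $V_0/Z_1$ acts faithfully and continuously on the sum of the Lie algebras of $\con(a)$ and $\con(a^{-1})$. It is therefore a $p$-adic Lie group. For a tidy subgroup $W\subseteq V/Z_1$, write $W=W^-W^0W^+$ for the factorization in Fact \ref{fact:nub}(1). Since $Z_1$ is compact, $W^0\subseteq V_0/Z_1$. So we may fix $W$ small enough that its three factors are pro-$p$ groups of finite rank.

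We claim that $W$ is a pro-$p$ group. Since $\con(a^{\pm1})\cap\lev(a)=1$, the multiplication map $W^-\times W^0\times W^+\to W$ is a bijection. When a compact group is a product of two closed subgroups, its Haar measure is the image of the product of theirs. Applying this to $W^0W^+$ and then to $W$, we see that the bijection preserves Haar probability measures. For any tidy $W_1\subseteq W$ it follows that
$$[W:W_1]=[W^-:W_1^-]\,[W^0:W_1^0]\,[W^+:W_1^+],$$
which is a power of $p$. Every open normal subgroup of $W$ contains such a $W_1$, and the claim follows.

A pro-$p$ group that is a product of finitely many closed subgroups of finite rank has finite rank, and is thus a $p$-adic Lie group \cite[Theorem 3.17 and Corollary 8.33]{DDMS}.
\end{proof}

\subsection{The kernel of the adjoint representation}\label{sub:kernel}

A $p$-adic Lie group can be far from linear. For instance, an amalgam of two copies of $H$ over a compact open subgroup has a free group in the kernel of its adjoint representation. We now show that nothing of this kind happens in $S$. We work in $L$, and keep the name $S$ for the image of $S$.

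Let $\fg=\Lie(L)$. For a homomorphism $\mu:A\to\Q$, let $\fg_\mu$ be the largest $A$-stable subspace on which every eigenvalue of $\Ad(a)$ has valuation $\mu(a)$, for all $a\in A$. We call $\mu$ a {\em weight} if $\fg_\mu\neq0$. Then $\fg=\bigoplus\fg_\mu$ and $[\fg_\mu,\fg_\nu]\subseteq\fg_{\mu+\nu}$. By \cite[Theorem 3.5]{Wa}, the Lie algebra of $\con(a)$ is
$$\fn(a)=\bigoplus_{\mu(a)>0}\fg_\mu.$$

For $a\neq1$, let $\fs$ be the subalgebra generated by $\fn(a)$ and $\fn(a^{-1})$. It is an ideal. The group $\Ad(S)$ is generated by elements $\exp(\ad X)$ with $X\in\fs$. So $S$ acts trivially on $\fg/\fs$, on $\fs/[\fs,\fs]$, on the center of $\fs$, and on $\Der(\fs)/\ad\fs$. Since $A$ maps into $S$, these four spaces have only the weight zero. Writing $\fs_\mu=\fs\cap\fg_\mu$, we conclude:
\begin{itemize}
\item[(i)] $\fs$ is generated by all the $\fg_\mu$ with $\mu\neq0$, so it does not depend on $a$.
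\item[(ii)] $\fs$ is perfect, and its center lies in $\fs_0$.
\item[(iii)] For $\mu\neq0$, the derivations of $\fs$ of degree $\mu$ are exactly those in $\ad\fg_\mu$.
\end{itemize}
The ideal $\fs$ is preserved by $S$ and by $V_0$, so we have a representation
$$\rho:L\to\Aut(\fs).$$
By (ii), $\rho$ is injective on each $\con(a)$.

Choose $a_0\in A$ such that $\mu\mapsto\mu(a_0)$ is injective on the set consisting of the weights and $0$. Let $W$ be tidy for $a_0$, and replace $L$ by its open subgroup $SW=S(W\cap\lev(a_0))$. Let $M$ be the centralizer of $S$ in $L$. It is a normal subgroup contained in $\ker\rho$.

\begin{proposition}\label{prop:kernel}
$\ker\rho=M$.
\end{proposition}

\begin{proof}
We will find an open dense subset of $L$ on which $\rho$ is injective modulo $M$.

For a ray $r=\Q_{>0}\,\mu$, with $\mu\neq0$, put $\fg_r=\bigoplus_{\nu\in r}\fg_\nu$. Let $G_r=\exp\fg_r$, computed in $\con(a)$ for some $a$ with $\mu(a)>0$. The choice of $a$ does not matter, because the exponential map of $\con(a)$ is $A$-equivariant, so that $G_r$ lies in $\con(b)$ whenever $\mu(b)>0$. Each $\con(a)$ is generated by the groups $G_r$ with $r$ positive on $a$.

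Let $L_0$ be the group of all $g\in L$ such that $\rho(g)$ preserves every $\fs_\mu$ and $g$ normalizes every $G_rM$. It contains $M$. It also contains $\lev(a_0)$. Indeed, an element of $\lev(a_0)$ preserves each $\fg_\mu$ by the choice of $a_0$, and it normalizes $\con(a_0^{\pm1})$, so it normalizes each $G_r$. Hence $L=SL_0$.

The kernels of the nonzero weights are rational lines which cut the plane $A\otimes\R$ into sectors. Call $a\in A$ {\em regular} if it lies on none of these lines. For regular $a$ put
$$\Omega_a=\con(a)\,L_0\,\con(a^{-1}).$$
This set depends only on the sector of $a$. It is a double coset for the subgroups $\con(a)L_0$ and $\con(a^{-1})$. In particular $\Omega_{a_0}$ is open, because it contains $W$.

\medskip
{\it Claim. The closure of $\Omega_a$ is the same for all regular $a$.}

\medskip
It suffices to compare elements $a$ and $a'$ in adjacent sectors. Choose $1\neq c\in A$ on the half-line between them. Let $r$ and $-r$ be the two rays that vanish on $c$, with $r$ positive on $a$. Then
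\begin{align*}
\con(a)&=\con(c)\rtimes G_r, & \con(a^{-1})&=\con(c^{-1})\rtimes G_{-r},\\
\con(a')&=\con(c)\rtimes G_{-r}, & \con(a'^{-1})&=\con(c^{-1})\rtimes G_{r},
\end{align*}
since the corresponding statements hold for the Lie algebras. So
$$\Omega_a=\con(c)\,(G_rG_{-r}L_0)\,\con(c^{-1}),\qquad
\Omega_{a'}=\con(c)\,(G_{-r}G_rL_0)\,\con(c^{-1}).$$
By symmetry, it is enough to show that $xy\in G_{-r}L_0G_r=G_{-r}G_rL_0$ for a dense set of pairs $(x,y)\in G_r\times G_{-r}$.

After replacing $a$ and $c$ by positive powers, they define cocharacters $\lambda_a$ and $\lambda_c$ of the algebraic group $\Aut(\fs)$, which act on $\fs_\mu$ by $t^{\mu(a)}$ and $t^{\mu(c)}$. Let $\mathbf J$ be the centralizer of $\lambda_c$. The cocharacter $\lambda_a$ determines connected unipotent subgroups $\mathbf U^\pm$ of $\mathbf J$, and a centralizer $\mathbf J_0$, such that multiplication
$$\mathbf U^-\times\mathbf J_0\times\mathbf U^+\to\mathbf J$$
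is an open immersion over $\Q_p$ \cite[Proposition 2.1.8]{CGP}. By (iii) we have $\mathbf U^\pm(\Q_p)=\rho(G_{\pm r})$. Since $a$ and $c$ are independent, $\mathbf J_0$ preserves every $\fs_\mu$.

The map $(x,y)\mapsto\rho(xy)\in\mathbf J(\Q_p)$ is polynomial in exponential coordinates. So $\rho(xy)$ lies in the image of this open immersion for all $(x,y)$ in a nonempty Zariski open subset of $G_r\times G_{-r}$. This subset is dense. For a pair in it there are $y'\in G_{-r}$ and $x'\in G_r$ such that
$$g=y'^{-1}xyx'^{-1}$$
preserves every $\fs_\mu$. We must check that $g$ normalizes $G_sM$ for every ray $s$.

Let $J$ be the subgroup of $L$ that normalizes both $\con(c)$ and $\con(c^{-1})$. It contains $G_{\pm r}$, and hence $g$. An element of $J\cap\ker\rho$ acts on $\con(c^{\pm1})$ with trivial derivative, so it centralizes these two groups. They generate $S$ by Lemma \ref{lem:perfect}. Thus $J\cap\ker\rho\subseteq M$.

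If $s\neq\pm r$, then $G_s$ lies in $\con(c)$ or in $\con(c^{-1})$, and $g$ normalizes $G_s$ because it preserves $\fg_s$. If $s=\pm r$ and $u\in G_s$, then $\rho(gug^{-1})=\rho(u')$ for some $u'\in G_s$. Both $gug^{-1}$ and $u'$ lie in $J$, so they agree modulo $M$. The same applies to $g^{-1}$. Hence $g\in L_0$, and the claim is proved.

\medskip
The common closure of the sets $\Omega_a$ is invariant under left multiplication by $L_0$ and by $\con(a)$ for every regular $a$. Since $L=SL_0$, the open set $\Omega=\Omega_{a_0}$ is dense in $L$.

Let $g\in\ker\rho$. Then $g\Omega$ meets $\Omega$, so $gqn=q'n'$ for some $q,q'\in\con(a_0)L_0$ and $n,n'\in\con(a_0^{-1})$. Hence $q^{-1}gq\in\Omega$. Write $q^{-1}gq=n_1ln_2$ with $n_1\in\con(a_0)$, $l\in L_0$ and $n_2\in\con(a_0^{-1})$. With respect to the grading of $\fs$, the map $\rho(l)$ is block diagonal, while $\rho(n_1)$ and $\rho(n_2)$ are unipotent and triangular in opposite senses. Their product is the identity, so all three are trivial. Thus $n_1=n_2=1$, and $g$ is conjugate to an element $l\in L_0\cap\ker\rho$.

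For $u\in G_r$ we have $lul^{-1}\in u'M$ with $u'\in G_r$, and applying $\rho$ gives $u'=u$. So $l$ centralizes $S$ modulo $M$. The map $u\mapsto u^{-1}lul^{-1}$ is then a homomorphism from $S$ to its center $S\cap M$. Since $S$ is perfect, this homomorphism is trivial. Hence $l\in M$, and so $g\in M$.
\end{proof}

\subsection{Lattices}

The next proposition proves Theorem \ref{thm:lie}(2).

\begin{proposition}\label{prop:lattice}
Suppose that $L$ contains a lattice $\Gamma_1$. Then $\fs$ is semisimple, each of its simple ideals contains a copy of $\Lie(H)$, and $\rho$ is a proper map onto an open subgroup of finite index in $Q=\Aut(\fs)$.
\end{proposition}

\begin{proof}
Let $\fr$ be the radical of $\fs$. Since $\fs$ is perfect, $\ad\fr$ consists of nilpotent endomorphisms, and $\exp(\ad\fr)$ is a unipotent group. Suppose that $0\neq X\in\fr\cap\fg_\mu$ for some $\mu\neq0$.

Let $E_n$ be the closed subgroup generated by the $W$-conjugates of $\exp(p^{-n}\Z_pX)$. These conjugates lie in $S$ and map into $\exp(\ad\fr)$. By Proposition \ref{prop:kernel}, $E_n$ is nilpotent. A compactly generated nilpotent tdlc group has a compact open normal subgroup \cite{Wi1}. The corresponding quotient of $E_n$ is nilpotent and generated by finitely many torsion elements, so it is finite. Thus $E_n$ is compact.

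The open subgroup $D=\bigcup_nE_nW$ is an increasing union of compact groups. Its lattice $\Gamma_1\cap D$ is therefore an increasing union of finite groups. Finite subgroups of $\GL(\fs)$ have bounded order, so $\rho(\Gamma_1\cap D)$ is finite. Pushing forward the invariant measure on $D/(\Gamma_1\cap D)$, we see that the closure of $\rho(D)$ has finite Haar measure, and so is compact. But it contains $\exp(\Q_p\ad X)$, which is unbounded by (ii). This is a contradiction.

Hence $\fr\subseteq\fs_0$. For $\mu\neq0$ we get $[\fr,\fg_\mu]\subseteq\fr\cap\fg_\mu=0$, so $\fr$ is central in $\fs$. By Levi's theorem a perfect Lie algebra with central radical is semisimple.

Each simple ideal $\fs_i$ is preserved by $S$, and it has a nonzero weight by (i). So $H$ acts nontrivially on $\fs_i$. The kernel of this action is finite, and its derivative embeds $\Lie(H)$ in $\Der(\fs_i)\cong\fs_i$.

Let $\widetilde Q$ be the group of $\Q_p$-points of the simply connected group with Lie algebra $\fs$. Its image $Q^+$ in $Q$ is open and of finite index. The group $\rho(S)$ is generated by the unipotent radicals of two opposite parabolic subgroups that are proper in every simple factor. Hence $\rho(S)=Q^+$ \cite[I.1.5 and I.2.3]{Ma}.

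It remains to prove that $\rho$ is proper. By Proposition \ref{prop:kernel}, the closure $\overline S$ is a topological central extension of $Q^+$. Prasad and Raghunathan \cite{PR} proved that an isotropic, simply connected, almost simple $p$-adic group has a universal topological central extension, with finite kernel. Let $\widehat Q$ be the product of these extensions over the factors of $\widetilde Q$. Each factor of $\widehat Q$ lifts continuously to $\overline S$, and the lifts commute because the factors are perfect. This gives a continuous homomorphism $\widehat Q\to\overline S$ over $Q^+$.

Its image, together with the center, generates $\overline S$. So the image contains $[S,S]=S$. Since $\widehat Q\to Q$ is proper, any subset of $S$ with bounded image in $Q$ is relatively compact in $L$. As $L=SW$, the map $\rho$ is proper.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm:complex}. }The group $G=\Aut(Y)$ is tdlc and acts properly on $Y$. The deck group $\Gamma$ is a cocompact lattice in $G$. Theorem \ref{thm:lie}(2) gives an open subgroup $O$ containing the image of $H$, and a proper homomorphism from $O$ onto a subgroup of finite index in $Q=\Aut(\fs)$. It also gives assertion (1).

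Since $O$ is open, $\Gamma_0=\Gamma\cap O$ is a cocompact lattice in $O$. It maps with finite kernel onto a cocompact lattice $\Delta$ in $Q$. The embeddings in (1) integrate to homomorphisms with finite kernel from the restriction of scalars of $\mathbf H$ to the simple factors of $Q$. So all these factors have rank at least $2$, and $\Delta$ is arithmetic by \cite[Chapter IX]{Ma}. This is (2).

The group $O$ has a compact generating set, because $Q$ does. Choose a vertex $y$ and a finite connected subcomplex $B\subseteq Y$ that contains $y$ and its images under this set. Then $Y_0=O\cdot B$ is connected. The group $O$ acts properly and cocompactly both on $Y_0$ and on the building of $Q$. So the two spaces are quasi-isometric by a coarsely $O$-equivariant map, which gives (3).

If $C$ is aspherical, then $\Gamma$ is torsion-free and $\Gamma_0\cong\Delta$. The inclusion $\Gamma_0\to\Gamma$ is then induced by a map $B_\Delta\to C$. $\diamond$

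\subsection{Actions of $S$-arithmetic groups}

Let $\Lambda=\mathbf G(\Z[1/p])$ and $\Lambda_0=\mathbf G(\Z)$. By strong approximation, $\Lambda$ is dense in
$$\widehat\Lambda=\mathbf G(\Q_p)\times\prod_{\ell\neq p}\mathbf G(\Z_\ell).$$
By the congruence subgroup property \cite{BMS,Mat}, the finite index subgroups of $\Lambda_0$ form a basis at the identity for the induced topology on $\Lambda$. We need two theorems of Shalom and Willis.

\begin{fact}[{\cite[Theorems 1.3 and 1.4]{SW}}]\label{fact:sw}
Let $\varphi$ be a homomorphism from $\Lambda$ to a tdlc group $G$.
\begin{enumerate}
\item $\varphi(\Lambda_0)$ normalizes a compact open subgroup of $G$.
\item Either $\varphi$ has finite kernel and discrete image, or $\varphi$ extends continuously to $\widehat\Lambda$.
\end{enumerate}
\end{fact}

Theorem \ref{thm:arith} must also cover homomorphisms that do not extend. We will show that the conjugation action on a suitable subquotient of $G$ always does.

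\bigskip
\noindent
{\bf Proof of Theorem \ref{thm:arith}. }Let $\Lambda$ act on $G$ by conjugation through $\varphi$. Call a subset of $G$ {\em periodic} if it is stable under a finite index subgroup of $\Lambda_0$. Let $\cW$ be the set of periodic compact open subgroups. By Fact \ref{fact:sw}(1) it has an element $U$.

The set $\cW$ is closed under finite intersections. It is $\Lambda$-invariant, because $\Lambda$ commensurates $\Lambda_0$. If $W\in\cW$ lies in $U$, then its normal core in $U$ belongs to $\cW$. So the intersection of all members of $\cW$ is a compact normal subgroup of $\langle U,\varphi(\Lambda)\rangle$. After passing to the quotient we may assume that $\cW$ is a basis at the identity. Let $N$ be the open subgroup generated by the $\Lambda$-conjugates of $U$.

We claim that $xW$ is periodic for all $x\in N$ and $W\in\cW$. If $x$ lies in some $U'\in\cW$, this holds because $W\cap U'$ has only finitely many cosets in $U'$. Suppose that it holds for $x$ and for $y$, for all $W$. Then $yWy^{-1}=(yW)(yW)^{-1}$ belongs to $\cW$, and
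$$xyW=\bigl(x\cdot yWy^{-1}\bigr)(yW)$$
is a product of periodic sets. The claim follows.

Let $\Xi$ be the set of all cosets $xW$ with $x\in N$, $W\in\cW$ and $W\subseteq N$. Give $\Sym(\Xi)$ the topology of pointwise convergence. Left multiplication embeds $N$ as a closed subgroup of $\Sym(\Xi)$. By the claim, the action of $\Lambda$ on $\Xi$ has stabilizers that are open in the congruence topology. It therefore extends to a continuous homomorphism $\widehat\Lambda\to\Sym(\Xi)$, whose image normalizes $N$. So we can form the tdlc group $N\rtimes\widehat\Lambda$.

Apply Theorem \ref{thm:lie}(1) to its subgroup $\mathbf G(\Q_p)$, obtaining groups $O'$ and $Z'$. The open subgroup $O'\cap\widehat\Lambda$ of $\widehat\Lambda$ contains $\mathbf G(\Q_p)$, so it has finite index. Hence
$$N_1=\bigcap_{\lambda\in\widehat\Lambda}\lambda(O'\cap N)\lambda^{-1}
\qquad\mbox{and}\qquad
Z=\bigcap_{\lambda\in\widehat\Lambda}\lambda(Z'\cap N)\lambda^{-1}$$
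are finite intersections. Both are $\Lambda$-invariant, $N_1$ is open in $G$, and $Z$ is compact and normal in $N_1$. The group $N_1/Z$ injects continuously into a finite product of copies of $O'/Z'$, so it is a $p$-adic Lie group. Then $O=N_1\varphi(\Lambda)$ and $Z$ are as required. $\diamond$

\bigskip
\noindent
{\bf Proof of Corollary \ref{cor:abstract}. }For (1), we may assume that $\Pi$ is generated by $\Sigma$ and the image of $\Lambda$, so that $\Pi$ commensurates $\Sigma$. The closure $G$ of the image of $\Pi$ in $\Sym(\Pi/\Sigma)$ is tdlc. The closure $U$ of the image of $\Sigma$ is compact and open, and its preimage in $\Pi$ is $\Sigma$. Take $O$ and $Z$ from Theorem \ref{thm:arith}.

If $Z$ is open, then its preimage in $\Pi$ is commensurable with $\Sigma$ and normalized by $\Lambda$. Otherwise $(U\cap O)Z/Z$ is an infinite compact $p$-adic Lie group, in which a finite index subgroup of $\Sigma$ has dense image. Compact $p$-adic Lie groups are linear over $\Z_p$ \cite[\S7.3]{DDMS}.

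For (2), apply Fact \ref{fact:sw}(2) with $G=\Aut(Y)$. If the action extends to $\widehat\Lambda$, then $\mathbf G(\Q_p)$ acts nontrivially because some orbit is unbounded, and Theorem \ref{thm:complex} applies. Otherwise $\varphi$ has finite kernel and discrete image. Let $U$ be a compact open subgroup normalized by $\varphi(\Lambda_0)$. Then $\pi_1(C)$ meets the open subgroup $U\varphi(\Lambda_0)$ in a lattice. This lattice maps with finite kernel onto a finite index subgroup of $U\varphi(\Lambda_0)/U$, which is the quotient of $\mathbf G(\Z)$ by a finite central subgroup. $\diamond$

\section{Explicit examples}\label{sec:examples}

The first two examples show that the conclusions cannot be strengthened in the obvious ways. The last two concern the hypotheses on the rank and on the field.

In the first two, $H=\SL_3(\Q_p)$ and $X$ is its building. We fix a torsion-free lattice $\Delta\leq H$, small enough that $B_\Delta=\Delta\backslash X$ is a simplicial complex.

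\bigskip
\noindent
{\bf An arithmetic subgroup of infinite index. }Form $C$ by attaching a cycle of three edges at every vertex of $B_\Delta$. Then $C$ is aspherical, and $\Gamma$ is the free product of $\Delta$ with a nontrivial free group. The universal cover $Y$ consists of a copy of $X$ with a pointed complex attached at each vertex. Up to isomorphism, this pointed complex depends only on the type of the vertex. Identify each of them with a fixed model for its type. Then $H$ acts on $Y$ by permuting them. The group $\Gamma_0$ of Theorem \ref{thm:complex} has property (T), so it is conjugate into $\Delta$ and has infinite index in $\Gamma$.

\bigskip
\noindent
{\bf An infinite compact kernel. }Now form $C$ by attaching two edges with free endpoints at every vertex of $B_\Delta$. Then
$$\Aut(Y)=\Bigl(\prod_{v\in X^{(0)}}\Z/2\Z\Bigr)\rtimes\Aut(X).$$
An open subgroup contains the product over all but finitely many vertices. If it also contains the image of $H$, then it contains the whole product, and so it is not a $p$-adic Lie group. Thus $Z$ is needed in Theorem \ref{thm:lie}.

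\bigskip
\noindent
{\bf An example in rank one. }Let $T$ be the $(p+1)$-regular tree, with its action of $\SL_2(\Q_p)$. Let $O\leq\Aut(T)$ be an open subgroup containing the image of $\SL_2(\Q_p)$. A compact normal subgroup of $O$ fixes a nonempty invariant subtree, so it is trivial. But every neighborhood of the identity in $O$ contains an involution that exchanges two distant branches. Since a $p$-adic Lie group has a torsion-free open subgroup, the conclusion of Theorem \ref{thm:lie} fails.

\bigskip
\noindent
{\bf An example in positive characteristic. }Let $K=\F_p((t))$, and let $G$ be the automorphism group of the building of $\SL_3(K)$. As in the previous example, an open subgroup $O$ containing the image of $\SL_3(K)$ has no nontrivial compact normal subgroup. It contains an open subgroup of $\Aut(K)$. By \cite{Ca}, $\Aut(K)$ contains the product of countably many copies of any finite $p$-group, so each of its open subgroups contains every finite $p$-group. Hence no open subgroup of $O$ is linear over a field. A version of Theorem \ref{thm:lie} over $K$ would have to allow for field automorphisms.

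\begin{thebibliography}{DDMS}

\bibitem[BFS]{BFS} U.~Bader, A.~Furman, R.~Sauer,
{\it Lattice envelopes},
Duke Math. J. {\bf 169} (2020), 213--278.

\bibitem[BMS]{BMS} H.~Bass, J.~Milnor, J.-P.~Serre,
{\it Solution of the congruence subgroup problem for $\SL_n$ $(n\geq3)$ and $\Sp_{2n}$ $(n\geq2)$},
Publ. Math. IH\'ES {\bf 33} (1967), 59--137.

\bibitem[BW]{BW} U.~Baumgartner, G.~A.~Willis,
{\it Contraction groups and scales of automorphisms of totally disconnected locally compact groups},
Israel J. Math. {\bf 142} (2004), 221--248.

\bibitem[Ca]{Ca} R.~Camina,
{\it Subgroups of the Nottingham group},
J. Algebra {\bf 196} (1997), 101--113.

\bibitem[CD]{CD} P.-E.~Caprace, T.~De Medts,
{\it Trees, contraction groups, and Moufang sets},
Duke Math. J. {\bf 162} (2013), 2413--2449.

\bibitem[CM]{CM} P.-E.~Caprace, N.~Monod,
{\it Isometry groups of non-positively curved spaces: discrete subgroups},
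J. Topol. {\bf 2} (2009), 701--746.

\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber, G.~Prasad,
Pseudo-reductive groups, 2nd ed., Cambridge Univ. Press, 2015.

\bibitem[DDMS]{DDMS} J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann, D.~Segal,
Analytic pro-$p$ groups, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[FM]{FM} B.~Farb, A.~Mohammadi,
{\it The extremal symmetry of arithmetic simplicial complexes},
arXiv:1006.3730.

\bibitem[FW]{FW2} B.~Farb, S.~Weinberger,
{\it Isometries, rigidity and universal covers},
Ann. of Math. {\bf 168} (2008), 915--940.

\bibitem[GW]{GW} H.~Gl\"ockner, G.~A.~Willis,
{\it Classification of the simple factors appearing in composition series of totally disconnected contraction groups},
J. Reine Angew. Math. {\bf 643} (2010), 141--169.

\bibitem[LZ]{LZ} A.~Lubotzky, R.~J.~Zimmer,
{\it Arithmetic structure of fundamental groups and actions of semisimple Lie groups},
Topology {\bf 40} (2001), 851--869.

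\bibitem[Ma]{Ma} G.~A.~Margulis,
Discrete subgroups of semisimple Lie groups, Springer, 1991.

\bibitem[Mat]{Mat} H.~Matsumoto,
{\it Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es},
Ann. Sci. \'Ecole Norm. Sup. {\bf 2} (1969), 1--62.

\bibitem[PlR]{PlR} V.~Platonov, A.~Rapinchuk,
Algebraic groups and number theory, Academic Press, 1994.

\bibitem[Pr]{Pr} G.~Prasad,
{\it Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits},
Bull. Soc. Math. France {\bf 110} (1982), 197--202.

\bibitem[PR]{PR} G.~Prasad, M.~S.~Raghunathan,
{\it Topological central extensions of semi-simple groups over local fields, I and II},
Ann. of Math. {\bf 119} (1984), 143--268.

\bibitem[Re]{Re} C.~D.~Reid,
{\it Dynamics of flat actions on totally disconnected, locally compact groups},
New York J. Math. {\bf 22} (2016), 115--190.

\bibitem[SVW]{SVW} Y.~Shalom, T.~N.~Venkataramana, G.~A.~Willis,
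{\it The Margulis Zimmer conjecture for nonuniform arithmetic groups},
arXiv:2607.17078.

\bibitem[SW]{SW} Y.~Shalom, G.~A.~Willis,
{\it Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity},
Geom. Funct. Anal. {\bf 23} (2013), 1631--1683.

\bibitem[St]{St} R.~Steinberg,
Lectures on Chevalley groups, Yale University, 1968.

\bibitem[VW]{VW} K.~Vinhage, Z.~J.~Wang,
{\it Local rigidity of higher rank homogeneous abelian actions: a complete solution via the geometric method},
Geom. Dedicata {\bf 200} (2019), 385--439.

\bibitem[Wa]{Wa} J.~S.~P.~Wang,
{\it The Mautner phenomenon for $p$-adic Lie groups},
Math. Z. {\bf 185} (1984), 403--412.

\bibitem[Wi1]{Wi1} G.~A.~Willis,
{\it Totally disconnected, nilpotent, locally compact groups},
Bull. Austral. Math. Soc. {\bf 55} (1997), 143--146.

\bibitem[Wi2]{Wi2} G.~A.~Willis,
{\it Tidy subgroups for commuting automorphisms of totally disconnected groups: an analogue of simultaneous triangularisation of matrices},
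New York J. Math. {\bf 10} (2004), 1--35.

\bibitem[Wi3]{Wi3} G.~A.~Willis,
{\it The nub of an automorphism of a totally disconnected, locally compact group},
Ergodic Theory Dynam. Systems {\bf 34} (2014), 1365--1394.

\end{thebibliography}
\end{document}
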